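\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.7cm]{geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{mainTh}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}\newcommand{\OO}{\mathcal O}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\Aut}{\operatorname{Aut}}\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\vol}{\operatorname{vol}}\newcommand{\mult}{\operatorname{mult}}
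\newcommand{\rk}{\operatorname{rk}}\newcommand{\ses}{\operatorname{ses}}
\newcommand{\wid}{\operatorname{wd}}\newcommand{\nd}{\operatorname{ndim}}
\newcommand{\ep}{\epsilon}\newcommand{\ta}{\tilde a}\newcommand{\tal}{\tilde\alpha}

\begin{document}

\title[Primitive abelian actions of higher rank]{Projective varieties with a primitive action of an abelian group of rank at least two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G=\Z^{\oplus r}$, $r\ge2$, act on a complex projective variety $X$, with all non-trivial elements of positive entropy. We prove that either a finite-index subgroup of $G$ preserves a non-trivial rational fibration, or the action is birational to a finite quotient of an action on an abelian variety. Nothing is assumed about the dimension, the canonical class or the periodic subvarieties. The same alternative holds for a single automorphism, unless its dynamical degrees have the form $\lambda^{\min\{p,k,n-p\}}$.
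\end{abstract}

\maketitle

\section{Introduction}

All varieties are complex. Let $X$ be a projective variety of dimension $n$ with an ample class $H$. The \emph{dynamical degrees} of $f\in\Aut(X)$ are
$$\lambda_p(f)=\lim_{j\to\infty}\big((f^{j*}H)^p\cdot H^{n-p}\big)^{1/j},$$
and $f$ has \emph{positive entropy} if $\lambda_1(f)>1$.

The action of a group $G$ on $X$ is \emph{primitive} if no finite-index subgroup preserves a dominant rational map $X\dashrightarrow B$ with $0<\dim B<n$. It is \emph{Kummer} if $X$ is birational to $T/F$, with $T$ an abelian variety and $F$ a finite group, in such a way that a finite-index subgroup of $G$ lifts to automorphisms of the variety $T$.

Dinh and Sibony \cite{DS} showed that an abelian group whose non-trivial elements have positive entropy has rank at most $n-1$, and asked about the case of equality. For $n\ge3$, Zhang \cite{Zh} proved that an action of rank $n-1$ is Kummer when $X$ is not rationally connected, or when a suitable adjoint divisor is pseudo-effective. We show that rigidity begins in rank two, in every dimension, and needs no hypothesis on $X$.

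\begin{theorem}\label{ThA}
Let $X$ be a projective variety and $G=\Z^{\oplus r}\subseteq\Aut(X)$, with $r\ge2$. Assume that every non-trivial element of $G$ has positive entropy. If the action is primitive, then it is Kummer.
\end{theorem}

An action of rank $n-1$ is primitive \cite[Lemma 2.10]{ZT}. So Theorem \ref{ThA} includes the rationally connected case left open in \cite{Zh}.

\begin{corollary}\label{CorA}
Let $n=\dim X\ge3$. Every action of $\Z^{\oplus n-1}$ on $X$ whose non-trivial elements have positive entropy is Kummer.
\end{corollary}

The method also applies to a single automorphism.

\begin{theorem}\label{ThB}
Let $f$ be a primitive automorphism of positive entropy of a projective variety of dimension $n$. If $f$ is not Kummer, there is an integer $1\le k\le n/2$ such that
$$\lambda_p(f)=\lambda_1(f)^{\min\{p,\,k,\,n-p\}}\qquad(0\le p\le n).$$
In particular, $f$ is Kummer whenever $\lambda_1(f)\ne\lambda_1(f^{-1})$.
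\end{theorem}

\begin{remark}
(1) There are non-Kummer automorphisms of positive entropy on K3 surfaces. They show that $r\ge2$ is needed in Theorem \ref{ThA}, and that the exception in Theorem \ref{ThB} occurs. Their products show that primitivity is needed.

(2) We do not classify the exceptions in Theorem \ref{ThB}, and we do not treat non-projective K\"ahler manifolds.
\end{remark}

\begin{setup}{\bf Related works.}
The closest earlier result is \cite{Zh}. The maximal rank case is studied further in \cite{HTZ}, and rank $n-2$ and fibred varieties in \cite{HL, Li}. Cantat and Zeghib \cite{CZ} obtain a Kummer conclusion for lattices of rank $n-1$. Theorem \ref{ThA} is an algebraic counterpart of the Katok--Spatzier rigidity programme for higher rank abelian actions (see \cite{RW}), with no hyperbolicity assumption.

In rank $n-1$, the sum of the nef eigenclasses of $G$ is big, and it is orthogonal to the Chern classes. This is the basis of \cite{Zh}. In lower rank there may be directions which no element expands, and periodic subvarieties of full entropy. So we need a different argument.
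\end{setup}

\begin{setup}{\bf The three ingredients of the proof.}

(1) Primitivity forces Seshadri constants to be large. This principle goes back to \cite{EKL, Na, HK}. It makes a twist of $\Omega_X$ positive along the ``leaves'' of the leading nef eigenclass.

(2) We glue sections along hyperplane arrangements, in order to spread this positivity from the leaves to $X$. The outcome is that $\Omega_X$ becomes positive after a twist by a class of arbitrarily small volume (Proposition \ref{key}). This is the main new step. It is in the spirit of Sommese's extension theorems \cite{So}, and uses a flag of eigenclasses as in \cite{DS}.

(3) Small volume forces equivariant $\mathbb G_m$- and $\mathbb G_a$-torsors to be virtually trivial. The determinant argument on $X\times X$ used here is borrowed from the recent proofs of canonical nonvanishing \cite{OA, LA}; we prove the variant that we need. It yields an invariant frame of $\Omega_X$, which we exclude by non-abelian Hodge theory \cite{Mo, CDY}.
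\end{setup}

\section{More general results}\label{general}

From now on $G\cong\Z^{\oplus r}$ with $r\ge1$, and we pass freely to finite-index subgroups. A \emph{$G$-variety} is a smooth projective variety with an action of such a subgroup. A \emph{cover} is a $G$-variety with an equivariant generically finite map onto the given one. Equivariant finite field extensions, and bases of equivariant rational fibrations, have models which are $G$-varieties: use normalization, Chow varieties and functorial resolution. \emph{Periodic} means fixed by a finite-index subgroup.

For classes in $N^1=N^1(X)_\R$ we write $x\le y$ if $y-x$ is nef, and $x\preceq y$ if $y-x$ is pseudo-effective. Pull-backs are often omitted. We take $H$ very ample, and put $K=K_X$, $\Omega=\Omega_X$. A curve class is \emph{movable} if it is non-negative on effective divisors. Let $\cV$ be a bundle, with tautological class $\xi$ on $\PP(\cV)$. The twist $\cV\langle x\rangle$ is \emph{generically ample} if the augmented base locus of $\xi+x$ does not dominate $X$. This property passes to tensor products and to generic quotients, and survives adding pseudo-effective classes to $x$. We use \cite{La} for standard facts, such as Siu's inequality $(y^n)\,x\preceq n(x\cdot y^{n-1})\,y$ for nef $x,y$. The letter $C$ denotes constants which may change from line to line.

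We consider two hypotheses on a $G$-variety $X$.
\begin{itemize}
\item[{\bf Hyp(P)}] The action is primitive. There are $f\in G$ with $\lambda:=\lambda_1(f)\ge\lambda_1(f^{-1})$, a movable class $\gamma\ne0$, and $\kappa\notin\{1,\lambda,\lambda^{-1}\}$, such that $f^*x\cdot\gamma=\kappa\,x\cdot\gamma$ for all $x\in N^1$.
\item[{\bf Hyp(sP)}] Hyp(P) holds, and every cover of $X$ is primitive and has irregularity $0$.
\end{itemize}
Note that $\lambda^{-1}<\kappa<\lambda$, that $\gamma$ is orthogonal to all $f$-periodic classes, and that Hyp(sP) passes to covers.

\begin{mainTh}\label{main}
An action satisfying Hyp(P) is Kummer.
\end{mainTh}

\begin{setup}{\bf Main Theorem \ref{main} implies Theorems \ref{ThA} and \ref{ThB}.}
We may assume $X$ smooth. In Theorem \ref{ThA}, the Perron--Frobenius theorem gives $\log\lambda_1=\max\chi$ on $G$, where $e^\chi$ runs over the characters of the common movable eigenclasses. If these $\chi$ were all proportional, non-trivial elements would have $\lambda_1$ equal or arbitrarily close to $1$. This is impossible, since spectral radii of integer matrices of fixed size form a discrete set. So there are $\chi,\chi'$ and $f$ with $0<|\chi(f)|<|\chi'(f)|$. Hyp(P) holds for $f$ or $f^{-1}$.

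For Theorem \ref{ThB}, put $\mu_p=\lambda_p(f)/\lambda_{p-1}(f)$. Xie \cite{Xi} proved that the image of $f^*-\mu_p$ contains no big class. Hence $\mu_p$ is the eigenvalue of a movable class. If $f$ is not Kummer, all $\mu_p$ lie in $\{\lambda,1,\lambda^{-1}\}$, where $\lambda=\max\lambda_1(f^{\pm1})$. They decrease and have product $1$, which gives the formula.
\end{setup}

\begin{lemma}\label{red}
If $X$ satisfies Hyp(P) and is not Kummer, then some $G$-variety satisfies Hyp(sP).
\end{lemma}

\begin{proof}
Let $X'$ be a Galois cover of $X$. By primitivity, a subfield of $\C(X')$ stable under $G$ and the Galois group has transcendence degree $0$ or $n$. Suppose $q(X')>0$. Then the Albanese map is generically finite, and the Kodaira dimension of $X'$ is $0$ or $n$. It is $0$, because $\lambda>1$. So $X'$ is birational to an abelian variety \cite{Ka}, and the action is Kummer. Thus all covers of $X$ have irregularity $0$.

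Let $X_1$ be a $G$-variety of least positive dimension which is equivariantly dominated by a cover of $X$. All covers of $X_1$ are primitive, of irregularity $0$. Take a Galois cover $X'$ on which the map to $X_1$ and its conjugates are morphisms. Their product is generically finite, by the first paragraph. So each non-zero movable eigenclass on $X$, pulled back to $X'$, has non-zero image under one of them. Hence $\kappa$ and $\lambda_1(f^{\pm1})$ occur on $X_1$ as on $X$.
\end{proof}

It remains to show that Hyp(sP) is impossible. \emph{We assume Hyp(sP) from now on.}

\begin{lemma}\label{per}
Every $f$-periodic line bundle on $X$ has $h^0\le1$. The $f$-periodic prime divisors are finite in number, and periodic. Let $\Delta$ be their sum and $U=X\setminus\Delta$. Then $\OO(U)=\C$, $b_1(U)=0$, and $U$ has no non-zero closed regular $1$-form.
\end{lemma}

\begin{proof}
Let $\cL$ be $f$-periodic with $h^0(\cL)\ge2$. By primitivity, some tensor product of the $g^*\cL$, $g\in G$, is big. But it is orthogonal to $\gamma$. This proves the first assertion. Consequently the $f$-periodic prime divisors are linearly independent in $\operatorname{Pic}(X)_\Q$, which is finite-dimensional, and $G$ permutes them. It follows that $\OO(U)=\C$ and $b_1(U)=0$. A closed regular $1$-form is exact by the algebraic de Rham theorem, hence zero.
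\end{proof}

Fix a non-zero nef common eigenclass $\alpha$ of $G$ with $f^*\alpha=\lambda\alpha$. Put
$$\Lambda_J=\lambda^{-J}f^{-J*}H .$$
The norm of $\Lambda_J$ is at most polynomial in $J$, while $\Lambda_J\cdot\gamma$ decays exponentially. The following is the key step.

\begin{proposition}\label{key}
There are $R'>0$ and $C$ such that
$$\Omega\big\langle R'K+J^C(\Delta+\alpha+\Lambda_J)\big\rangle$$
is generically ample for all large $J$.
\end{proposition}

\section{Preliminary results}

Let $M$ be a big $\Q$-divisor on a smooth projective variety $Y$ of dimension $d$, and let $y$ be a very general point. Let $B_s(y)$ be the intersection of the supports of the effective $\Q$-divisors $\sim_\Q M$ with multiplicity $>s$ at $y$. The \emph{width} $\wid(M)$ is the supremum of those $s$ with $B_s(y)\ne Y$. The \emph{Seshadri constant} $\ses(M)$ is the supremum of those $s$ for which $y$ is isolated in $B_s(y)$. It is also the asymptotic order of jet separation at $y$, and
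$$\ses(M)\le\vol(M)^{1/d}\le\wid(M).$$
See \cite{AI}. The next lemma is a variant of \cite{Na, HK}.

\begin{lemma}\label{ses}
Let $S$ be a finite set of automorphisms of $Y$ with $(g^{\pm1})^*M\preceq cM$ for $g\in S$. There is $C=C(c,d)$ with the following property. If $\wid(M)>C\ses(M)$, then $S$ preserves a rational fibration with fibres of dimension strictly between $0$ and $d$. Moreover, for divisible $m$, the fibre through $y$ contains a curve $\Gamma\ni y$ on which the moving part of $|mM|$ has degree $<2m\ses(M)\mult_y\Gamma$.
\end{lemma}

\begin{proof}
Enlarge $c\ge1$ so that the $cM-(g^{\pm1})^*M$ are big. If $C$ is large, there is $s\ge2\ses(M)$ such that $B_s(y)$ and $B_{(c+2)s}(y)$ have the same dimension $e$ at $y$, with $0<e<d$. Let $\Phi(y)\ni y$ be an $e$-dimensional component of $B_s(y)$. It moves in a family $\Phi(z)\ni z$, for $z$ near $y$.

Let $\Psi\ni y$ be any component of $B_{cs}(y)$. By the differentiation lemma \cite[Proposition 2.3]{EKL}, a divisor $\sim_\Q M$ of multiplicity $>(c+2)s$ at $y$ has multiplicity $>s$ along $\Psi$. Hence $\Phi(z)\subseteq B_{(c+2)s}(y)$ for very general $z\in\Psi$. By dimension and continuity, $\Phi(z)=\Phi(y)$ for such $z$ near $y$. So $\Phi(y)$ is the only component of $B_{cs}(y)$ through $y$, and the $\Phi(y)$ form a fibration. It is invariant, because $B_s(gy)\subseteq gB_{cs}(y)$ near $gy$.

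The moving part of $|mM|$ has Seshadri constant at most $m\ses(M)$, which gives a curve $\Gamma$ with the stated degree. For divisible $m$ it lies in $B_{2\ses(M)}(y)$, hence in $\Phi(y)$.
\end{proof}

Put $\ep_n=1/(n2^{n})$.

\begin{lemma}\label{trans}
Suppose that the global sections of $\Sym^{2e}\Omega\otimes\cL$ generate a subsheaf whose rank is more than $1-\ep_n$ times the full rank. Then $\Omega\langle\frac1nK+\frac1e\cL+A\rangle$ is generically ample for every ample class $A$.
\end{lemma}

\begin{proof}
Let $V$ be a general fibre of $\Omega$, and $0\ne y\in V^*$. The map $\partial_y^e:\Sym^{2e}V\to\Sym^eV$ is onto. So it sends the values of global sections onto a subspace $W$ of relative codimension $<1/n$.

Let $\tau$ be the $n$-linear form on $\Sym^eV$ with $\tau(v_1^e,\dots,v_n^e)=\det(v_i)^e$. Use an $SU(n)$-invariant norm. By Schur's lemma, projecting one argument to $W^\perp$ multiplies $\|\tau\|^2$ by the relative codimension of $W$. Hence $\tau$ does not vanish on $W^n$. So some section $\tau(\partial_y^es_1,\dots,\partial_y^es_n)$ of $\Sym^{ne}\Omega\otimes K^e\otimes\cL^n$ is non-zero at $y$.
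\end{proof}

\begin{lemma}\label{leaf}
There is a rational $R>0$ such that $\Omega\langle RK+\delta H+\delta^{-n-1}\alpha\rangle$ is generically ample for all small $\delta>0$.
\end{lemma}

\begin{proof}
The classes $H+t\alpha$ satisfy the hypothesis of Lemma \ref{ses} uniformly in $t$. By primitivity their Seshadri constants are at least $t^{1/n}/C$. So a rational ample class $A$ close to $\delta H+\delta^{-n}\alpha$ has $\ses(A)>n+1$. It suffices to show that $\Omega\langle RK+CA\rangle$ is generically ample, with $R,C$ depending only on $n$.

Let $\cF$ be a foliation of rank $e$ on a smooth model of $X$. The sections of $mA$ generically generate the jets of order $(n+1)m$ along $\cF$. Taking determinants, $A+\frac{n+1}{e+1}K_\cF$ is pseudo-effective, and hence so is $A+K_\cF$. In particular $K+A\succeq0$.

By \cite{BCHM}, the big class $K+2A$ has a minimal model. So some smooth model $X'$ carries an ample $\Q$-divisor $L\preceq K_{X'}+2A$ with $(K_{X'}+2A)L^{n-1}\le2L^n$. Then $AL^{n-1}\le2L^n$. The maximal destabilizing subsheaf of $T_{X'}$ is a foliation if its slope is positive. So $\mu_{\max}(T_{X'})\le2L^n$ and $\mu_{\max}(\Omega_{X'})\le2nL^n$.

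For $j\le m$ put $\cE_j=\Sym^j\Omega_{X'}\otimes\OO(mA+tmL)$. The jet bundle $J^m(mA)$ contains a trivial subsheaf of full rank. Therefore
$$\sum_j h^0(\cE_j)\ge\Big(\sum_j\rk\cE_j\Big)\,h^0(tmL).$$
By the Le Potier--Simpson estimate \cite[Theorem 3.3]{Lan}, every subsheaf $\cE\subseteq\cE_j$ satisfies
$$h^0(\cE)\le\rk\cE\cdot\big(t+2n+2+o(1)\big)^nm^nL^n/n!.$$
Take $t$ large in terms of $n$. Then for some even $j\in[m/2,m]$, the sections of $\cE_j$ generate a subsheaf of relative rank $>1-\ep_n$. Push these sections down to $X$, and apply Lemma \ref{trans}.
\end{proof}

Let $P$ be a line bundle on $Y$. Indices $1,2$ denote pull-backs to $Y\times Y$. We consider rank two bundles $\cV$ on $Y$ and $\cV'$ on $Y\times Y$, of one of two kinds.
\begin{itemize}
\item[(m)] $\cV=\OO\oplus P$ and $\cV'=P_1\oplus P_2$.
\item[(a)] $P$ is given by an effective divisor, $\cV$ is an extension of $\OO$ by $P$ with class $\eta\in H^1(Y,P)$, and $\cV'$ is the extension of $\OO$ by $P_1\otimes P_2$ with class $\eta_1-\eta_2$.
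\end{itemize}
The bundle $\cV'$ restricts to $\cV$ on general slices, and splits on the diagonal. Let $Z=\PP(\cV')$, with tautological class $\zeta$.

\begin{lemma}\label{frob}
Assume that $\pm P\preceq cM$, and that $\mu_{\max}(\Omega_Y|_\Gamma)\le c\,M\cdot\Gamma$ for the normalized general member $\Gamma$ of every covering family of curves. Then
$$\ses(\zeta+M_1+M_2)\le C(c,d)\wid(M).$$
\end{lemma}

\begin{proof}
Write $w=\wid(M)$. The left side $s$ is at most $1$, the degree of a fibre. Put $q=\lceil(2d+2)/s\rceil$. We assume that $qw$ is small and derive a contradiction.

Fix a very general $z\in Z$, over $(x,y)$. Let $\mathbf e$ be the exceptional divisor of the blow-up of $Y$ at $x$. By \cite{BDPP}, this blow-up has a covering family of curves $\Gamma$ with $M\cdot\Gamma<2w\,\mathbf e\cdot\Gamma$. For a divisible $m$, the sections of $mq(\zeta+M_1+M_2)$ separate jets of order $(2d+1)m+1$ at $z$. Reduce these data modulo a large prime $p$. We suppress Frobenius twists of the ground field.

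Multiply $\lfloor p/m\rfloor$ such sections, and correct the remainder by one of finitely many fixed sections. We obtain a line bundle $\cL=pqM+O(1)$ such that the sections of $pq\zeta+\cL_1+\cL_2$ surject onto $\OO_z/\mathfrak m_z^{[p]}$. Let $u$ be the fibre coordinate. Apply $1-(u\partial_u)^{p-1}$ in case (m), and $\partial_u^{p-1}$ in case (a). The resulting sections are polynomials in $u^p$, and they still surject onto $\OO_{(x,y)}/\mathfrak m^{[p]}$. Put $\cE=F_*\cL$, of rank $p^d$. By the projection formula, $(\cE\boxtimes\cE)(q\zeta)$ is globally generated at $z$. Choose $p^{2d}$ sections which form a basis at $z$.

We estimate their rank over the diagonal. A general point of $Z$ over $(x,x)$ lies on a section of $Z$ over the diagonal. So the rank there is at most
$$h^0(Y,\cE\otimes\cE\otimes P^{q'})=h^0(Y,F^*F_*\cL\otimes\cL\otimes P^{pq'}),\qquad q'\in\{q,2q\}.$$
The bundle $F^*F_*\cL$ has a filtration whose quotients are subbundles of $\cL\otimes\Omega_Y^{\otimes j}$, $j\le dp$ \cite{Su}. The twist of $T_Y|_\Gamma$ by $(c+1)M$ is ample. It stays ample modulo $p$, and so do its tensor powers. Hence a non-zero section of $\Omega_Y^{\otimes j}\otimes\cL^2\otimes P^{pq'}$ has at most $Cpq\,M\cdot\Gamma$ zeros on a general $\Gamma$. Its order at $x$ is thus at most $Cpqw$. So the $h^0$ above is at most $p^d(Cpqw+d)^d\le p^{2d}/2$.

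Restrict the determinant of the chosen sections to the slice over $\{x\}\times Y$. It is a non-zero section of $\Sym^{qp^{2d}}\cV\otimes(\det\cE)^{p^d}$, and it vanishes to order $\ge p^{2d}/2$ at $x$. The same holds for its image in a suitable graded line bundle. Since $c_1(\cE)\equiv p^{d-1}(\cL+\frac{p-1}2K_Y)$, that line bundle has degree at most $Cqp^{2d}M\cdot\Gamma$ on $\Gamma$. Thus $1/2\le Cqw$, a contradiction.
\end{proof}

\section{Proof of Proposition \ref{key}}

Replacing $f$ by a power, we assume that it fixes each component of $\Delta$. Let $k$ be the numerical dimension of $\alpha$. Let $\hat X=\PP(\Omega)$, and write $\hat Y$ for the inverse image of $Y\subseteq X$. Fix an ample class $\hat H$ on $\hat X$, and put $D=\xi+RK$, with $R$ as in Lemma \ref{leaf}. This class is $f$-invariant.

\begin{setup}\label{flag}{\bf A flag of eigenclasses.}
We define invariant closed cones $\mathcal C_i\subset N^1$, starting from the nef cone $\mathcal C_0$. Put $I_i=\mathcal C_i\cap-\mathcal C_i$. Let $\rho_i$ be the spectral radius of $f^{-1*}$ on $N^1/I_{i-1}$. If $\rho_i\le1$, we stop and put $i_1=i-1$. Otherwise $\sum_{p\ge0}z^pf^{-p*}H$, taken modulo $I_{i-1}$, has a pole at $z=1/\rho_i$, by Pringsheim's theorem. Its leading coefficient gives $a_i\in\mathcal C_{i-1}\setminus I_{i-1}$ with $f^{-1*}a_i\in\rho_ia_i+I_{i-1}$. Put $\mathcal C_i=\overline{\mathcal C_{i-1}+\R a_i}$. Then
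$$\lambda\ge\rho_1\ge\dots\ge\rho_{i_1}>1,$$
and the interior of $\mathcal C_i$ is the sum of $I_i$ and the ample cone.

Put $\Pi_0=1$ and $\Pi_i=\Pi_{i-1}a_i^{l_i}$, where $l_i\ge0$ is the largest exponent for which this product has positive degree. By induction, $\Pi_i$ is a limit of products of ample classes, it is an eigenclass, and it annihilates $I_i$. All this is meant in products with divisors. We record three facts.

(1) \emph{$\alpha^k\Pi_i$ has positive degree.} Otherwise there is $\Theta=\Pi_{j-1}\alpha^ua_j^v$ such that $\Theta\alpha$ and $\Theta a_j$ are non-zero and $\Theta\alpha a_j=0$. By the Hodge index theorem, the ratio of $\Theta\alpha H_1\cdots H_e$ to $\Theta a_jH_1\cdots H_e$ does not change when one of the ample classes $H_1,\dots,H_e$ is changed (cf.\ \cite{DS}). So $\Theta\alpha$ and $\Theta a_j$ are proportional. But their eigenvalues differ.

(2) \emph{Given $\ep>0$ and finitely many $z_\nu\in I_i$, there is $z\in I_i$ with $z+\ep H\ge z_\nu$ for all $\nu$.} Indeed, for large $t$ each $ta_i-z_\nu+\ep H/2$ is ample modulo $I_{i-1}$. Now use induction on $i$.

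(3) \emph{If $\rho_i=\lambda$, then for all small $\ep$ and all $J$ there is $b\in a_i+I_{i-1}$ with $-\ep\Lambda_J\le b\le\ep^{-C}\Lambda_J$.} Indeed, the series defining $a_i$ then converges in $N^1$ for $z<1/\lambda$, with a nef sum of size polynomial in $(1-z\lambda)^{-1}$. This gives the case $J=0$. Then apply $\lambda^{-J}f^{-J*}$.
\end{setup}

\begin{setup}\label{faces}{\bf Approximants and faces.}
We approximate $a_i$ by ample classes $\ta_i$, which are real multiples of rational classes. The conditions imposed on $\ta_i$ are finitely many of the form
$$\|\ta_i-a_i\|<\ep\ \text{ in }N^1/I_{i-1},\qquad \ta_i\ge a_i+z-\ep H\quad(z\in I_{i-1}).$$
They can be met by \ref{flag}(2). We also take ample $\tal$ close to $\alpha$. The choices are made in the order $\ta_{i_1},\dots,\ta_1,\tal$, and the conditions on each may depend on the earlier ones. This defines a filter, to which the words \emph{good} and $o(1)$ refer. The filter is preserved by \emph{transport}, that is, by applying $f^{p*}$ and dividing by the eigenvalues.

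An $\ta_i$-\emph{hyperplane} is a very general member of a fixed very ample system $|q\ta_i|$, and likewise for $\tal$. A \emph{face} is an intersection of hyperplanes. Its \emph{type} is the corresponding monomial in $\alpha$ and the $a_i$. Intersection numbers on a face are divided by the product of the numbers $q$ involved. By \ref{flag}(2) and Siu's inequality, we have $\pm x\preceq o(1)H$ on a face in each of the following cases:
\begin{itemize}
\item $x\in I_i$ or $x=\ta_{i+1}-a_{i+1}$, and the type is divisible by $\Pi_i$;
\item $x=\alpha$, and the type is divisible by $\alpha^k$.
\end{itemize}
We call such $x$ \emph{negligible}. Adding it changes volumes by $o(1)$.

The integer $m$ is divisible, and tends to infinity after all other choices. For a space $W$ of sections on $\hat Y$, let $\nd W$ be $\dim W$ divided by $m^{\dim\hat Y}$ and by the product of the $q$'s. A set of $h$ hyperplanes in $|q\ta|$ has \emph{weight} $hq/m$. Thus sums over hyperplanes become integrals over weights. Error terms $o(1)$ are omitted. When a class must be rational, we perturb its ample part slightly.

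A \emph{b-divisor} means a $\Q$-Cartier divisor on a birational model, identified with its pull-backs. We write $N\vee N'$ for the maximum of two b-divisors. A \emph{system of accuracy $\ep$} is an effective b-divisor $N$ over $\hat X$, not dominating $X$, such that $D+\ep H+c\alpha-N$ is nef for some $c$. On a face $F$ of type $\alpha^k\Pi_i$, put
$$v_L(N)=\nd H^0\big(\hat F,m(D+L-N)\big).$$
If $L\ge2\ep H$, then $v_L(N)$ has a positive lower bound depending only on $L$.
\end{setup}

\begin{lemma}\label{van}
Let $Y$ be a face of type $\alpha^{k-1}\Pi_{i-1}a_i^v$ with $v<l_i$. There are an effective $\Q$-divisor $E_0$ supported on $\Delta$, and a number $s_0$, such that for good approximants
$$H^1\big(\hat Y,\,m(\xi+x+cE_0-s_1\tal-s_2\ta_i)\big)=0$$
whenever $c\ge1$, $x\le cH$ and $s_1,s_2\ge cs_0$. The same holds for the types $\alpha^u$ with $u\le k-2$, omitting $\ta_i$.
\end{lemma}

\begin{proof}
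Put $\beta=\alpha+a_i$ and $\tilde\beta=\tal+\ta_i$. (In the second case $\beta=\alpha$ and $i=1$.) Let $V$ be a general intersection of members of $|H|$ which meets $Y$ in a surface. Let $Q$ be the intersection form of this surface, on divisors of $Y$.

\emph{Step 1: some $C(\beta+z)-2H$, with $z\in I_{i-1}$, is big on $V$.} By \ref{flag}(1), an ample $b\in\beta+\ep H+I_{i-1}$ satisfies $Hb^{e-1}\Pi_{i-1}V\le Cb^{e}\Pi_{i-1}V$. Here $e$ is the complementary degree, and $C$ is independent of $\ep$. Replace $b$ by an ample class in $b+ta_{i-1}+I_{i-2}$, with $t\gg0$. Comparing coefficients of $t^{l_{i-1}}$, we get the same kind of inequality for $\Pi_{i-2}$. Continue down to $\Pi_0$, apply Siu's inequality, and take $\ep$ small.

Fix a rational class $G_0\le C(\beta+z)-2H$ which is big on $V$. For good approximants, $G_0\le C\tilde\beta-H$.

\emph{Step 2: there is an effective $\Q$-divisor $E'$ on $X$, independent of the approximants, with $Q(G_0-E',\Gamma)\ge0$ for all prime divisors $\Gamma\subset Y$.} Choose an effective $\Q$-divisor on the universal family of the $V$'s which restricts to the class $G_0$ on the general member. The universal family is a bundle over $X$ with irreducible fibres. Let $E'$ be the part of the divisor pulled back from $X$, and $\mathcal B$ the rest. The points of $X$ whose fibres lie in $\mathcal B$ form a set of codimension $\ge2$. It meets $Y$ in codimension $\ge2$. So for general $V$, no component of the curve $\Gamma\cap V$ lies in $\mathcal B$.

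\emph{Step 3.} Let $E$ be the periodic part of $E'$, and let $\Gamma$ be another component of $E'$. Some $f^p\Gamma$ is not a component of $E'$, so $Q(C\tilde\beta-H,f^p\Gamma)\ge0$. By transport, $Q(H,\Gamma)\le C\,Q(\tilde\beta,\Gamma)$ for good approximants. Also $\Gamma\cap Y$ is irreducible, and $Q(\tilde\beta,\tilde\beta)$ has a positive limit. Hence for a large fixed $s$, the class $G_1=s\tilde\beta-H-E$ has $Q(G_1,G_1)>0$ and is $Q$-non-negative on all effective divisors of $Y$. Both properties persist under scaling and under adding nef classes.

\emph{Step 4: a line bundle $G_1$ with these two properties has $H^1(Y,-G_1)=0$.} This is Mumford's argument. A non-split extension of $\OO(G_1)$ by $\OO$ is unstable, by Bogomolov's inequality. So there is an effective $\Gamma\ne0$ with $Q(G_1-2\Gamma,H)>0$ and $Q(G_1-\Gamma,\Gamma)\le0$. Then $G_1-2\Gamma$ lies in the open positive cone, and $Q(\Gamma,\Gamma)\ge Q(G_1,\Gamma)\ge0$. Thus $0<Q(G_1-2\Gamma,\Gamma)\le-Q(\Gamma,\Gamma)\le0$, which is absurd.

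Finally, $\Sym^m\Omega$ is the kernel of a map between direct sums of bundles $\OO(jH)$ with $j\le Cm$. To see this, take symmetric powers of such a presentation of $\Omega$. Steps 3 and 4 now give the lemma.
\end{proof}

\begin{setup}\label{arr}{\bf Arrangements.}
We glue in two situations.
\begin{itemize}
\item[(I)] $Y$ has type $\alpha^{k-1}\Pi_{i-1}$, with $l_i\ge1$. Put $(k_1,k_2)=(1,l_i)$ and $\ta=\ta_i$, and let $b\in a_i+I_{i-1}$.
\item[(II)] $Y=X$. Put $(k_1,k_2)=(k,0)$, and omit $\ta,b,t_2$.
\end{itemize}
Let $N$ be a system of accuracy $\ep$, let $L\ge2\ep H$, let $E\ge0$ be supported on $\Delta$, and put
$$\cG=D+E+L+t_1\alpha+t_2b .$$
Take $\tal$-hyperplanes of total weight $R_1\ge(1+\sigma)t_1$, with equality in (II), and $\ta$-hyperplanes of total weight $(1+\sigma)t_2$. A $(u_1,u_2)$-\emph{face} is the intersection of $Y$ with $k_1-u_1$ hyperplanes of the first kind and $k_2-u_2$ of the second.

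For a face $S$ with $u_1=0$, put $V_S=H^0(\hat S,m(\cG-E-N))$. For any face $S$, let $W_S$ consist of the sections of $m\cG$ on $\hat S$ which restrict into $V_F$ on every $(0,0)$-face $F\subseteq S$. Put
$$v=v_L(N)=\nd V_F,\qquad\phi_S(x_1,x_2)=v\,\frac{x_1^{u_1}x_2^{u_2}}{u_1!\,u_2!},\qquad\phi_S=\phi_S(t_1,t_2).$$
If $u_1=0$, then up to negligible classes $\cG-E-N$ is the sum of the nef classes $D+L-N$ and $t_2\ta$. So
\begin{equation}\label{leafdim}\nd W_S\ge\nd V_S\ge\phi_S\qquad(u_1=0).\end{equation}

We need a \emph{slope bound} $\mu$. By this we mean that, on a face with $u_j\ge1$, no non-zero section of $m\cG$ vanishes on hyperplanes of the $j$-th kind of weight $t_j+\mu$. Restricting to a general $(1,0)$- or $(0,1)$-face and taking degrees, we can take $\mu=C(1+\|E\|+\|L\|)$.

When $E$ is fixed and $L\to0$, we can take $\mu\to0$. To see this, compute the degrees with $f^{p*}\hat H$. We have $D+E+L\le Cf^{p*}\hat H$ as soon as $L\le f^{p*}H$, with $C$ independent of $p$. The types are eigenclasses. So the bound becomes $C\lambda^p$ for $j=1$ and $C\rho_i^{-p}$ for $j=2$. Take $p\ll0$ and $p\gg0$, respectively.
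\end{setup}

\begin{lemma}\label{glue}
\begin{itemize}
\item[(1)] The sections in $W_S$ which vanish on given hyperplanes of weights $x_1,x_2$ form a space with
$$\nd\le\phi_S\big((t_1+\mu-x_1)_+,(t_2+\mu-x_2)_+\big),$$
provided that $\sigma t_j\ge\mu$.
\item[(2)] Given $E_1\ge0$ supported on $\Delta$, there are $E\ge E_1$ and $s$, both of size $O(1+\|E_1\|+\|L\|)$ and independent of $L$ when $L\le H$, with the following property. Assume $\sigma t_j\ge s,\mu$ and $\nu:=\mu/\min t_j\le1$. Assume that on each $(1,0)$-face $S$, the elements of $W_S$ coming from $\cG-E+E_1$ have $\nd\ge(1-\eta)vt_1$. Then
$$\nd W_Y\ge\big(1-C(1+\sigma)^n(\nu+\eta_2)\big)\phi_Y,\qquad\eta_2=\sigma^2+2(1+\sigma)\eta .$$
\item[(3)] In case (I), assume moreover that $\sigma t_1=\sigma t_2=s$, that $L\le H$, and that $L\le f^{-p*}H$ for some $p\ge0$. Then (2) holds with
$$\eta_2=\frac{s^2(\rho_i/\lambda)^p}{t_1t_2}+\Big(1+\frac{s\rho_i^p}{t_2}\Big)\eta .$$
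\end{itemize}
\end{lemma}

\begin{proof}
(1) Filter the space by vanishing on further hyperplanes of one kind, one at a time. Each quotient embeds in the analogous space of a smaller face. The filtration ends at weight $t_j+\mu$. Conclude by induction.

(2) Apply Lemma \ref{van} successively, to obtain $E_1\le E_2\le\dots\le E$ and $s$ with the following property. On a face $S$ with $u_1\ge1$ and $e=u_1+u_2\ge2$, every section of $m(\cG-E+E_e)$ on a union of hyperplanes of weights $\ge t_j+s$ extends to $\hat S$. Here we use $b\le\ta+o(1)H$. We construct sections of $m(\cG-E+E_e)$ on $S$ by induction on $e$. The faces with $u_1=0$ are covered by \eqref{leafdim}. Every $(0,0)$-face of $S$ lies on the union that we use. So it is enough to count sections on that union.

Add the hyperplanes one at a time. When $\Gamma$ is added, the dimension grows at least by the dimension available on $\Gamma$, minus the dimension of the possible mismatches along the intersection of $\Gamma$ with the earlier hyperplanes. Intersections of type divisible by $\alpha^{k+1}$ or $\Pi_ia_i$ have degree $o(1)$, and can be ignored.

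On a $(2,0)$-face, this count gives
$$\int_0^{(1+\sigma)t_1}v\big((1-\eta)t_1-x\big)\,dx=(1-\eta_2)\phi_S .$$
On a $(1,1)$-face, with hyperplanes of weights $t_1+s_1$ and $t_2+s_2$, it gives
\begin{equation}\label{grid}
\begin{aligned}
&(t_1+s_1)vt_2+(t_2+s_2)(1-\eta)vt_1-(t_1+s_1)(t_2+s_2)v\\
&\qquad=v\big(t_1t_2-s_1s_2-\eta t_1(t_2+s_2)\big).
\end{aligned}
\end{equation}
Here we take $s_j=\sigma t_j$.

Now let $e\ge3$, and suppose that each hyperplane $\Gamma$ of $S$ carries $\nd\ge(1-\eta_{e-1})\phi_\Gamma$. Order the hyperplanes so that at time $x\in[0,1+\sigma]$ the weights $xt_1,xt_2$ have been used. Filter the mismatches on $\Gamma$ by vanishing on the earlier hyperplanes, in this order. Apply (1) to each quotient and sum. Since $e-1\ge2$, the mismatches at time $x$ have
$$\nd\le\phi_\Gamma\big((1+\nu)^{e-1}-(1+\nu-x)_+^{e-1}\big).$$
So $\Gamma$ contributes at least $\phi_\Gamma((1-x)_+^{e-1}-C\nu-\eta_{e-1})$. The sum of $t_j\phi_\Gamma$ over the two kinds is $e\phi_S$. Integrating in $x$, we get $\eta_e\le C(1+\sigma)(\nu+\eta_{e-1})$.

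(3) The classes $D$ and $E_e$ are invariant. So transport of Lemma \ref{van} by $f^{-p}$ gives the extension property on $(1,1)$-faces with $s_1=s\lambda^{-p}$ and $s_2=s\rho_i^p$. Use \eqref{grid} with these values, adding auxiliary $\ta$-hyperplanes up to weight $t_2+s_2$. There are no $(2,0)$-faces in case (I), and the rest of the proof is unchanged.
\end{proof}

We now prove the following statement by descending induction on $i$.

\smallskip\noindent
{\bf Flat($i$).} \emph{There is $E\ge0$ supported on $\Delta$ with the following property. For every ample $L$ and $\ep>0$, there is a system $N$ of accuracy $\ep$ such that, for some arbitrarily good approximants, a face $S$ of type $\alpha^{k-1}\Pi_i$ carries a b-divisor $N'\ge-E$ over $\hat S$ for which $D+\ep H-N'$ is nef, and}
$$v_L(N\vee N')\ge\max\{v_L(N),v_L(N')\}-\ep$$
\emph{on a very general $\tal$-hyperplane of $S$.}
\smallskip

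It is enough that $D+\tau-N'$ be nef for a class $\tau\preceq\ep'H$ on $S$, with $\ep'$ small. Indeed, one can then add to $N'$ an effective divisor of degree $O(\ep')$.

Flat($i$) supplies the hypothesis of Lemma \ref{glue}(2). By nefness, the sections of $m(D+L+t\alpha-N')$ on $\hat S$ have $\nd\ge t\,v_L(N')$. Requiring them to vanish along $N$ on $\tal$-hyperplanes of weight $R_1$ leaves
\begin{equation}\label{edge}\nd\ge t\,v_L(N)-(t+R_1)\ep .\end{equation}

\begin{lemma}\label{base}
Flat($i_1$) holds, with $E=0$.
\end{lemma}

\begin{proof}
Let $F$ be a face of type $\alpha^k\Pi_{i_1}$ and $d=\dim\hat F$. Fix an ultrafilter of good approximants. For a nef class $P$ on a model of $\hat X$, let $\psi(P)$ be the tuple of the multilinear forms
$$(x_1,\dots,x_{d-e})\mapsto\lim P^e\cdot x_1\cdots x_{d-e}\cdot\hat F\qquad(0\le e\le d)$$
on $N^1(\hat X)$. Let $|\psi|$ be the sum of their values at $\hat H$. This is a norm on the cone of tuples which are non-negative on nef classes. If $P\preceq P^+$ are nef, then $\psi(P^+)-\psi(P)$ lies in this cone.

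For $y\ge(n+1)x\gg0$, consider the effective b-divisors $N$, not dominating $X$, for which $P=D+e^{-x}H+e^y\alpha-N$ is nef. They exist by Lemma \ref{leaf}, and they are closed under minima. Let $w(x,y)$ be the supremum of $|\psi(P)|$. This function is bounded, decreasing in $x$ and increasing in $y$.

Let $\bar w(\theta)$ be a fixed Banach limit of $w(2^h,2^h\theta)$ as $h\to\infty$. It is bounded and increasing. Given $\ep'>0$, take a large power $\theta$ of $2$ with $\bar w(4\theta^2)-\bar w(\theta)<\ep'/2$. Put $y=\theta x$, $x'=4y$ and $y'=\theta x'$. By shift invariance, there are arbitrarily large $x$ with
$$2w(x,y')-w(x,y)-w(x',y')<\ep'.$$
Choose nearly optimal $N',N,N^+$ for $(x,y)$, $(x',y')$, $(x,y')$, with $N^+\le N,N'$. Let $P',P,P^+$ be their nef classes. Each of the differences $\omega=\psi(P^+)-\psi(P)$ and $\omega=\psi(P^+)-\psi(P')$ has norm $O(\ep')$.

Transport the b-divisors and the approximants by $f^{-p}$. This acts on $\psi$ by the $p$-th power of a fixed linear operator $T$. By the definition of $i_1$, the class $f^{-p*}H$ grows at most polynomially modulo $I_{i_1}$. So $T^p\psi(P^+)$, and hence $T^p\omega$, is uniformly bounded for $0\le p\le e^{x/C}$. Put $j=\lceil(x+y)/\log\lambda\rceil$, which is $O(x)$. The Jordan form of $T$ now shows that $\|T^j\omega\|\le C\ep'$ for large $x$.

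Transport by $f^{-j}$. Then $N$ becomes a system of accuracy tending to $0$ as $x\to\infty$, because $e^{-x'}f^{-j*}H\to0$. The twist belonging to $N'$ becomes $e^{-x}f^{-j*}H+e^y\lambda^{-j}\alpha$. It is nef and has small degree on $S$, so it is $\preceq\ep'H$ there. All three twists are small on $F$. So $v_L(N)$, $v_L(N')$ and $v_L(N^+)$ agree up to $O(\ep')$. Finally, $v_L(N\vee N')\ge v_L(N)+v_L(N')-v_L(N^+)$ by linear algebra.
\end{proof}

\begin{lemma}\label{step}
If $\rho_i<\lambda$, then Flat($i$) implies Flat($i-1$).
\end{lemma}

\begin{proof}
We may assume $l=l_i\ge1$. We use situation (I), with $E$ and $s$ given by Lemma \ref{glue} for $L\le H$. Let $L_0$ and $\ep_0$ be the data for Flat($i-1$).

Choose $t$ small, then $T$ large, then $R_0\gg T,s$, then $\eta_0$ small. Put $t_1=t_2=t$, $\sigma=s/t$, $R_1=R_0+1$ and $L=\delta H$. Next choose $p$ large, then $\delta$ small, so that $\mu$ is small. Finally apply Flat($i$) to $L$, with $\ep$ small.

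Write $Z$ for an $\tal$-hyperplane of $Y$, and put $v'=vt^l/l!$. By \eqref{edge} and Lemma \ref{glue}(3), $\nd W_Y\ge(1-\eta_0)tv'$. This is where $\rho_i<\lambda$ is used. By \eqref{leafdim} and Lemma \ref{glue}(1), $V_Z$ has relative codimension $O(\mu/t)$ in $W_Z$. So the sections which restrict into $V_Z$ on every $Z$ of the arrangement have $\nd\ge(1-2\eta_0)tv'$.

Let hyperplanes of total weight $R_0$ specialize to a single very general $Z_0$. On a smooth model carrying $N$, the condition imposed by these hyperplanes says that the restriction of a section to the divisor $m(N+E)$ is divisible by the product of their equations. This is a closed condition, so the dimension does not drop in the limit. The limit sections lie in the graded series
$$\cS_m=H^0\big(\hat Y,\,m(\cG-\min\{N+E,\,R_0Z_0/q\})\big).$$
They are determined by their restrictions to other hyperplanes of weight $t+\mu$. So $\nd(\cS_m|_Z\cap V_Z)\ge(1-3\eta_0)v'$ for very general $Z$.

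Let $m_0(N'+E)$ be the fixed b-divisor of $\cS_{m_0}$, for $m_0$ large and divisible. Put
$$P=\cG-E-N,\qquad P'=\cG-E-N',\qquad P''=\cG-E-N\vee N'.$$
The class $P'$ is nef over $\hat Y$, and $P$ is nef over $\hat Z$ up to negligible classes. By Fujita approximation for graded series \cite{KK}, $\vol_{\hat Z}P''\ge(1-5\eta_0)\vol_{\hat Z}P$. By the Diskant inequality \cite{BFJ}, $P''\succeq(1-\eta_1)P$ on $\hat Z$, where $\eta_1\to0$ with $\eta_0$. Hence
\begin{equation}\label{low}\vol_{\hat Z}(P''+L_0)\ge(1-C\eta_1)\vol_{\hat Z}(P+L_0).\end{equation}

For a bound in the other direction, filter the sections of $m(P'+L_0+T\tal)$ on $\hat Y$ by their order along $Z_0$. In terms of weight, this order $x$ is at most $T+C$. The leading coefficient at order $x$ vanishes along $m(1-x/R_0)(N+E)$. Also $N+E\preceq C\hat H$ over $\hat Z_0$. On the other hand, $P'+L_0$ is nef, so these sections have $\nd\ge T\vol_{\hat Z}(P'+L_0)/(\dim\hat Z)!$. Comparing, we get
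\begin{equation}\label{up}\vol_{\hat Z}(P'+L_0)\le\vol_{\hat Z}(P+L_0)+C/T+CT/R_0,\end{equation}
where $C$ depends only on $L_0$ and $E$.

The twist $\delta H+t\alpha+tb$ lies between $-CtH$ and $CtH$ on $Y$, for the order $\preceq$. So \eqref{low} and \eqref{up} give Flat($i-1$).
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{key}]
Let $i_0\ge0$ be the number of $i$ with $\rho_i=\lambda$. By Lemmas \ref{base} and \ref{step}, Flat($i_0$) holds. Fix a large $J$, and put $\sigma=1/J$ and $L_{i_0}=\Lambda_J$.

For $i=i_0,\dots,1$ in turn, we make the following choices. (If $l_i=0$, simply put $L_{i-1}=L_i$.) Take $E,s,\mu$ for situation (I) with $L=(1+\sigma)L_i$, starting from the previous divisor $E$. Put $\tau_i=J\max\{s,\mu\}$. By \ref{flag}(3), choose $b_i\in a_i+I_{i-1}$ with $\sigma L_i+\tau_ib_i$ ample and $b_i\le J^C\Lambda_J$. Put
$$L_{i-1}=(1+\sigma)L_i+\tau_ib_i .$$
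Finally take $E,s,\mu$ for situation (II) with $L=L_0$, and take $t\ge J\max\{s,\mu\}$ larger than all $\tau_i$. These choices can be made with
$$L_0\le J^C\Lambda_J,\qquad t\le J^C,\qquad J^C\Delta-E\text{ effective}.$$
Only now do we choose $N$, by Flat($i_0$) for $L_{i_0}$ with $\ep$ very small.

We claim the following for $i\le i_0$. On a face of type $\alpha^{k-1}\Pi_i$, consider the sections of $m(D+E+L_i+t\alpha)$, with the divisor $E$ reached at that stage, which vanish along $N+E$ on $\tal$-hyperplanes of weight $(1+\sigma)t$. They have
$$\nd\ge(1-C/J)\,t\,v_{L_i}(N).$$
For $i=i_0$ this is \eqref{edge}. To pass from $i$ to $i-1$, multiply by a general section of $m(L_{i-1}-L_i)$. Since $v_L(N)\le(1+C/J)v_{L_i}(N)$, this gives the hypothesis of Lemma \ref{glue}(2), with $(t_1,t_2)=(t,\tau_i)$ and $\eta,\nu=O(1/J)$. As before, $V_Z$ has relative codimension $O(1/J)$ in $W_Z$. The claim for $i-1$ follows.

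By the claim for $i=0$ and situation (II), $\nd W_X\ge(1-C/J)\phi_X$. Let $\mathcal H$ be the subsheaf of $\Sym^m\Omega\otimes\OO(m(RK+E+L_0+t\alpha))$ generated by global sections. Suppose that its relative rank is at most $1-\ep_n$.

On a $(0,0)$-face $F$, use the valuation given first by coordinates at a general point of $F$, and then by a linear flag in the fibre $\PP^{n-1}$. Since $N$ does not dominate $X$, the Okounkov body of $V_F$ projects onto the whole standard simplex in the last $n-1$ coordinates. For sections of $\mathcal H$, these coordinates take at most $\rk\mathcal H$ values. By convexity of the body, the elements of $V_F$ which lie in $\mathcal H$ have relative dimension at most $1-c$, with $c=c(n)>0$. The proof of Lemma \ref{glue}(1) then gives $\nd W_X\le(1-c)(1+C/J)\phi_X$. This is a contradiction for large $J$.

So the relative rank exceeds $1-\ep_n$, and Lemma \ref{trans} proves the proposition.
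\end{proof}

\section{Proof of Main Theorem \ref{main}}

We keep assuming Hyp(sP), and derive a contradiction. All the results above apply to every cover of $X$.

\begin{lemma}\label{frame}
The regular $1$-forms on $U$ do not generate $\Omega$ at the generic point.
\end{lemma}

\begin{proof}
Assume the contrary. After blowing up, $\Delta$ has simple normal crossings. The wedge of $n$ independent regular forms is a section of some $K+m\Delta$, so its zeros are periodic by Lemma \ref{per}. Thus these forms are a frame on $U$. As $\OO(U)=\C$, the regular vector fields on $U$ form a Lie algebra $\mathfrak g$ with $T_U=\mathfrak g\otimes\OO_U$. The formula $\nabla_vw=[v,w]$, for $v\in\mathfrak g$, defines a $G$-invariant flat connection on $T_U$.

We first show that $\nabla$ has regular singularities. By Mochizuki \cite[Chapter 16]{Mo}, its semisimplification underlies a wild harmonic bundle adapted to the Deligne--Malgrange filtration, unique up to flat automorphisms. The eigenvalues of the Higgs field are multivalued algebraic $1$-forms. They are closed \cite[Lemma 3.11]{Mo2}, and by uniqueness $G$ permutes them. So on a cover they become closed forms with periodic poles. They vanish by Lemma \ref{per}. Hence the harmonic bundle is tame, and $\nabla$ is regular.

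Next, Campana's core \cite{Ca} of $(X,\Delta)$ is $G$-equivariant. It is not birational, since $(K+\Delta)\cdot\gamma=0$. So it is constant, that is, $U$ is special. By \cite{CDY}, every linear representation of the fundamental group of a special smooth quasi-projective variety has virtually nilpotent image. If the monodromy group of $\nabla$ were infinite, a characteristic finite \'etale cover of $U$ would thus have $b_1>0$, against Lemma \ref{per}.

So on a cover, $\nabla$ has an algebraic flat frame. Its coefficients in a basis of $\mathfrak g$ are constant, by Lemma \ref{per}. Therefore $\mathfrak g$ is abelian, and the dual forms are closed. This contradicts Lemma \ref{per}.
\end{proof}

\begin{lemma}\label{square}
There is no rational fibration $X\times X\dashrightarrow B$, with $0<\dim B<2n$, which is preserved by the diagonal action of a finite-index subgroup of $G$ and by the exchange of factors.
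\end{lemma}

\begin{proof}
Let $\cF\subset T_1\oplus T_2$ be the tangent sheaf of such a fibration. Consider $\cF\cap T_1$, and the saturated projection of $\cF$ to $T_1$. Each is given by a Pl\"ucker section $\cL\boxtimes\cL'\to\bigwedge^eT_1$, with $\cL,\cL'$ periodic. Since $h^0(\cL'^{-1})\le1$, it does not depend on the second point. So both define invariant foliations on $X$ with algebraic leaves, and both are $0$ or $T_X$. By symmetry, $\cF$ is generically the graph of an isomorphism $\varphi:T_1\to T_2$.

The polar divisor of $\varphi$ is periodic. By Lemma \ref{per} and the K\"unneth formula, it is disjoint from $U\times U$. So $\varphi(\cdot,y)$, for general $y$, contradicts Lemma \ref{frame}.
\end{proof}

\begin{lemma}\label{fib}
Let $\pi:Y\to X_0$ be an equivariant surjection of smooth projective varieties, with connected fibres and $q(Y)=0$. Assume that the acting group preserves no non-trivial rational fibration of $X_0$, and that some invariant line bundle is ample on the general fibre of $\pi$. Let $h:Y\dashrightarrow B$ be an invariant fibration with $\dim B>0$, whose general fibres are not contracted by $\pi$. Then $Y$ has a periodic line bundle with $h^0\ge2$.
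\end{lemma}

\begin{proof}
We may assume that the action on $B$ is regular. The families of irreducible curves of bounded degree which join two general points of a general fibre of $\pi$ are finite in number, and they are permuted by the group. Let $B\dashrightarrow B'$ be the quotient by chains of their images and of the limits of these images \cite[IV.4]{Ko}. It is equivariant, and $Y\dashrightarrow B'$ factors through $X_0$. The hypothesis on $h$ excludes $\dim B'=\dim X_0$. So $B'$ is a point.

Then $N_1(B)$ is spanned by the components of these curves \cite[IV.3.13]{Ko}. They have finitely many numerical classes, which are permuted. So an ample class on $B$ is periodic. Take its transform on $Y$.
\end{proof}

\begin{setup}\label{small}{\bf Classes of small volume.}
Taking determinants in Proposition \ref{key}, and enlarging $C$, we see that $K+\frac12J^C(\Delta+\alpha+\Lambda_J)$ is big. Put
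$$M=K+J^C(\Delta+\alpha+\Lambda_J).$$
With constants independent of $J$, we have $\pm K,\Delta\preceq CM$, and $\Omega\langle CM\rangle$ is generically ample. Also $(g^{\pm1})^*M\preceq CM$ for the generators $g$ of $G$, because they commute with $f$ and scale $\alpha$.

We use two kinds of data $(Y,P,M_Y)$, with a map $\pi:Y\to X$.

(i) $Y=X$, the line bundle $P$ is periodic with $P+C_1M\succeq0$, and $M_Y=P+2C_1M$.

(ii) $Y$ is an equivariant resolution of a minimal periodic subvariety of the full flag bundle of $\Omega$ among those dominating $X$, and $P$ is the Pl\"ucker bundle.

In (ii), the general fibres of the subvariety are all projectively equivalent. This follows from Rosenlicht's theorem, since $X$ has no non-constant invariant function. A closed orbit of the stabilizer of a fibre defines a periodic subset dominating $X$. So by minimality the fibres are closed orbits, and their components are rational homogeneous. Replacing $X$ by a cover, we assume them connected. Then $q(Y)=0$, and no periodic divisor of $Y$ dominates $X$. A non-empty periodic linear system has a periodic member, by Borel's fixed point theorem. So it is pulled back from $X$ up to a fixed part, and periodic line bundles on $Y$ have $h^0\le1$.

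Still in (ii), choose $C_2$ such that the stable base locus of $P+C_2M$ does not dominate $X$, and put $B=P+2C_2M$. Then $\pm P,M\preceq CB$. Embed the flag bundle in $\PP(\mathcal W)$, with $\mathcal W=\bigotimes_j\bigwedge^j\Omega$. Then $\Omega_Y$ is generically a quotient of an extension built from $\pi^*\Omega$ and a quotient of $\bigwedge^2\mathcal W\otimes P^{-2}$. So $\mu_{\min}(\Omega_Y|_\Gamma)\ge-C\,B\cdot\Gamma$ on general members of covering families. By \cite{BDPP}, $K_Y+C_3B\succeq0$ for some $C_3\ge1$. Put $M_Y=K_Y+2C_3B$.

In both cases $M_Y$, or a nearby rational class, satisfies the hypotheses of Lemmas \ref{ses} and \ref{frob} uniformly in $J$. On a curve through a very general point which is contracted by $\pi$, the moving part of $|mM_Y|$ has degree at least $m$ times the multiplicity. Moreover,
\begin{equation}\label{vol}\vol(M_Y)\to0\quad\text{as }J\to\infty .\end{equation}
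To see this, let $H_Y$ be ample, $d=\dim Y$, and put $\gamma_p(x)=\pi_*(x\cdot f^{p*}H_Y^{d-n})\cdot\gamma$. This form is non-negative on pseudo-effective classes. On classes from $X$ it is a fixed positive multiple of $\gamma$. On periodic classes it tends to $0$ as $\kappa^p\to0$. Siu's inequality, applied to $\pi^*H$ and to Fujita approximations of $M_Y$, now gives $\vol(M_Y)\le C\|M_Y\|^{d-1}M\cdot\gamma$. The right side is at most $J^C(\lambda\kappa)^{-J}$.
\end{setup}

\begin{proposition}\label{tors}
Let $(Y,P,M_Y)$ be as in \ref{small}, and let $\cV,\cV'$ be of kind (m) or (a). In case (a), assume that $\eta$ is an eigenvector of $G$, and that $\cV'\langle C(M_{Y,1}+M_{Y,2})\rangle$ is generically ample with $C$ independent of $J$. Then $h^0(Y,\Sym^j\cV\otimes\cL)\ge2$ for some $j$ and some periodic line bundle $\cL$.
\end{proposition}

\begin{proof}
Let $w=\wid(M_Y)$. By \eqref{vol}, $\ses(M_Y)\to0$. So the fibres of a fibration given by Lemma \ref{ses} are not contracted by $\pi$, and Lemma \ref{fib} excludes such a fibration. Hence $w\le C\ses(M_Y)\le C\vol(M_Y)^{1/d}$, and $w\to0$.

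The diagonal action of $G$ and the exchange of factors lift to $Z=\PP(\cV')$. The generic ampleness assumed in case (a) also holds in case (m). Put $M_Z=\zeta+2C(M_{Y,1}+M_{Y,2})$. It satisfies the hypothesis of Lemma \ref{ses} for these lifts, uniformly in $J$. It has volume at least $\vol(M_Y)^2$, because $\zeta+C(M_{Y,1}+M_{Y,2})$ has a moving part of degree one on the general fibre of $Z\to Y\times Y$. Thus
$$\wid(M_Z)\ge w^{2d/(2d+1)}/C,\qquad\ses(M_Z)\le Cw,$$
the second inequality by Lemma \ref{frob}.

For large $J$, Lemma \ref{ses} gives an invariant fibration of $Z$. Its fibres are not contracted by $Z\to X\times X$, by the same degree comparison. By Lemmas \ref{square} and \ref{fib}, some periodic line bundle $j\zeta+\cL\boxtimes\cL'$ on $Z$ has two independent sections. Their ratio is non-constant over a general slice of $Y\times Y$ in one of the two directions. Restrict to that slice.
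\end{proof}

\begin{proof}[Proof of Main Theorem \ref{main}]
By Lemma \ref{red}, it suffices to contradict Hyp(sP).

In case (m), Proposition \ref{tors} says that two distinct bundles $\cL\otimes P^j$ have sections. Each has $h^0=1$. So a non-zero multiple of $P$ is a difference of periodic divisors. In \ref{small}(ii), $P$ is ample on the general fibre, which meets no periodic divisor. Hence $Y\to X$ is generically finite. So, on a cover, $\Omega$ has an invariant complete flag. After blowing up, it is a flag of subbundles
$$0=\cS_0\subset\cS_1\subset\dots\subset\cS_n=\Omega_U .$$

Apply the same conclusion to \ref{small}(i), with $P$ the determinant of a quotient of $\Omega$ in this flag. We find that the $\cS_{i+1}/\cS_i$ are torsion on $U$. The associated cyclic covers are equivariant, because $\OO(U)=\C$. So we may assume that all $\cS_{i+1}/\cS_i$ are trivial.

We show by induction that $\cS_i$ is trivial. Assume $\cS_i=W\otimes\OO_U$, with $W=H^0(U,\cS_i)$. The extension $\cS_{i+1}$ is given by a map $W^*\to H^1(U,\OO)$, whose image is $G$-stable. Suppose that the image is non-zero, and take an eigenvector $\eta\ne0$ in it. For large $m$, it comes from an eigenvector in $H^1(X,P)$, where $P=\OO(m\Delta)$. Let $\cV,\cV'$ be the corresponding bundles of kind (a).

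On $U$, the bundle $\cV$ is a quotient of $\cS_{i+1}\cong\bigwedge^i\cS_{i+1}^*$. So it is a quotient of $\bigwedge^iT_U\cong\bigwedge^i\bigwedge^{n-1}\Omega_U$. On $U\times U$, the bundle $\cV'$ is a subbundle of $\cV\boxtimes\cV$, and hence also a quotient of it, by self-duality. Since $\Delta\preceq CM$, it follows that $\cV'\langle C(M_1+M_2)\rangle$ is generically ample. So Proposition \ref{tors} gives $h^0(\Sym^j\cV\otimes\cL)\ge2$, for some $j$ and some periodic $\cL$.

The fibre derivation $\partial_u$ acts nilpotently on this space. Its kernel is $H^0(P^j\otimes\cL)$, which has dimension at most one. So there is a section $s$ such that $\partial_us$ is a non-zero element of the kernel. The section $\partial_us$ has no zero on $U$. Hence $s/\partial_us$ splits $\cV$ over $U$, against $\eta\ne0$.

Therefore $\Omega_U$ is trivial. This contradicts Lemma \ref{frame}.
\end{proof}

\end{document}
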